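# Every Jimbo–Miwa–Ueno tau function is an explicit limit of block Toeplitz determinants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cafasso and Wu identified the Jimbo–Miwa–Ueno (JMU) tau function, the Sato–Segal–Wilson (SSW) tau function and a limit of block Toeplitz determinants, for dressing problems on a circle. We prove such an identification for all isomonodromic deformations in the sense of Jimbo, Miwa and Ueno. The rank, the number and order of the poles, and the monodromy data are arbitrary. The Fourier coefficients defining the symbol are single integrals of elementary functions, and there is no correction factor. The point of the Grassmannian is always a direct sum of copies of one fixed point. In particular, we obtain Fredholm determinant formulas for the general tau functions of Painlevé I, II and IV, valid in the whole complex plane.

## 1. Introduction

### 1.1 Previous results

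Cafasso and Wu [CW] consider the Riemann–Hilbert problem on the unit circle with jump $g^{-1}\gamma$, where $\gamma$ extends outside the circle and $g$ is entire. They prove
$$\tau_{JMU}=\tau_{SSW}=D_\infty(g^{-1}\gamma),$$
where $D_\infty$ is the Szegő–Widom limit and $\tau_{JMU}$ is Bertola's generalized tau function [B10]. The strongest extensions I know are the following.

- Gavrylenko and Lisovyy [GL] gave Fredholm determinants for Fuchsian systems with generic monodromy. Cafasso, Gavrylenko and Lisovyy [CGL] extended the Widom constant to disjoint closed curves, covering Painlevé VI, V, III and the Garnier system. These kernels are built from solutions of auxiliary Riemann–Hilbert problems, which in higher rank are generally not explicit.
- Bertola [B17] attached a Fredholm determinant to an analytic jump on one closed curve. Its logarithmic derivative is the Malgrange form plus a correction.
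- Desiraju treated the Ablowitz–Segur solutions of Painlevé II [D19]. She then treated generic homogeneous Painlevé II, up to a correction term [D21]. The latter paper asks for determinant formulas for Painlevé I, II and IV, and leaves Painlevé I, Painlevé IV and inhomogeneous Painlevé II open.
- For general irregular systems, Miwa [M] proved that $\tau_{JMU}$ is holomorphic. Palmer [P] identified its zeros, using a determinant bundle and local models defined by integral equations.

There are also versions on the torus [DDG] and for $q$-difference equations [DR]. I know of no explicit determinant formula for a general irregular system. The obstacle is that Stokes rays intersect, and the local problem at an irregular pole is itself transcendental.

### 1.2 Setting

Let $a_1,\dots,a_p\in\mathbb P^1$ be distinct. The local coordinate at $a_\nu$ is $\zeta_\nu=z-a_\nu$, or $1/z$ if $a_\nu=\infty$. A pole at infinity stays fixed. At each pole we are given the following data; the index $\nu$ is often dropped.

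**(D1)** A traceless matrix $Q=\operatorname{diag}(q_1,\dots,q_n)$, polynomial in a negative fractional power of $\zeta$. Its coefficients depend holomorphically on parameters called the *irregular times*.

**(D2)** A time-independent $SL_n$-valued function $P(\zeta)$ whose entries are finite linear combinations of terms $\zeta^c\log^k\zeta$. We require that $P(e^{2\pi i}\zeta)=P(\zeta)\hat M$ with $\hat M$ constant, and that $\theta=PQP^{-1}$ is a polynomial in $1/\zeta$.

**(D3)** Angles $\alpha_0<\dots<\alpha_\ell<\alpha_{\ell+1}=\alpha_0+2\pi$, and Stokes factors $S_k=1+s_kE_{ij}$ for $1\le k\le\ell$. The indices $i\ne j$ depend on $k$. The function $e^{q_i-q_j}$ decays exponentially as $\zeta\to0$ in a fixed sector around $\arg\zeta=\alpha_k$, locally uniformly in the times.

**(D4)** A path from a base point to the ray $\arg\zeta=\alpha_0$, and a connection matrix $C_\nu\in SL_n$. The local monodromies $C_\nu\hat M(S_1\cdots S_\ell)^{-1}C_\nu^{-1}$ must define a monodromy representation of the punctured sphere.

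The times $t$ are the irregular times and the finite pole positions. They range over $\mathcal T$, the product of any domain of irregular times on which (D3) holds and a small polydisc of pole positions.

**Problem $\mathcal P(t)$.** Find a multivalued holomorphic $SL_n$-valued function $Y$ on the punctured sphere, with the given monodromy, such that
$$\hat Y_\nu:=Y\,C_\nu S_1\cdots S_k\,P^{-1}e^{-\theta}\qquad(\alpha_k\le\arg\zeta\le\alpha_{k+1},\ \ 0\le k\le \ell)$$
is bounded near each $a_\nu$.

The jumps of $\hat Y_\nu$ are exponentially close to $1$. By Cauchy's formula, $\hat Y_\nu$ therefore has one asymptotic power series in all sectors, which may be differentiated termwise. Hence $\mathcal A=Y'Y^{-1}$ is rational. The tau function is defined, up to a constant factor, by $d\log\tau_{JMU}=\omega$, where
$$\omega=\sum_{a_\nu\ne\infty}\Big(\operatorname*{res}_{a_\nu}\tfrac12\operatorname{tr}\mathcal A^2\,dz\Big)da_\nu-\sum_\nu\operatorname*{res}_{a_\nu}\operatorname{tr}\big(\hat Y_\nu^{-1}\hat Y_\nu'\,\delta\theta_\nu\big)dz .\tag{1}$$
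Here $\delta$ is the differential in the irregular times.

This setting contains that of [JMU]. A scalar gauge transformation, which changes $\tau$ by an elementary factor, makes their system traceless. Take $P=\zeta^\Lambda$ with $\Lambda$ the formal exponent, so that $\theta=Q$. Write each Stokes matrix as a product of elementary factors and put these on nearby rays. The non-leading coefficients of $Q$ are then unrestricted in $\mathcal T$. With $T=Q+\Lambda\log\zeta$ one has $\operatorname{res}\frac12\operatorname{tr}\mathcal A^2=\operatorname{res}\operatorname{tr}(\hat Y^{-1}\hat Y'T')$ at a finite pole, so (1) is the JMU form.

The setting also allows resonant and ramified poles, such as the pole in the Painlevé I system.

### 1.3 The result

Let $w$ be the coordinate on the unit circle, and let $H=H_+\oplus H_-$ be the Hardy splitting of vector-valued $L^2$, with projections $p_\pm$. Suppose $\gamma H_+$ is the graph of $\mathsf h:H_+\to H_-$. Suppose $g^{-1}$ preserves $H_+$, with blocks $\mathsf a:H_+\to H_+$ and $\mathsf b:H_-\to H_+$. As in [SW, CW], put
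$$\tau_{SSW}(g;\gamma)=\det(1+\mathsf a^{-1}\mathsf b\,\mathsf h).$$
Write $T_l(J)=(J_{j-k})_{0\le j,k\le l}$ for the block Toeplitz matrices of a loop $J$. Define
$$\beta(w)=1-\sqrt{1-1/w}=\sum_{k\ge1}\beta_kw^{-k},\qquad \gamma_*=\begin{pmatrix}I&0\\ \beta I&I\end{pmatrix}.$$

Let $\rho$ be a rational function of degree $D$. The Bézout matrix of its numerator and denominator gives a rational row $\mathbf r$ and column $\mathbf c$ of length $D$, with poles only at those of $\rho$, such that
$$\frac{\rho(z)-\rho(z')}{z-z'}=\mathbf r(z)\mathbf c(z').$$
Put $\Omega_\rho(z)=\mathbf c(z)\mathbf r(z)$.

**Theorem 1.** *Fix any data (D1)–(D4) and put $N=np+1$. The finite construction of §4 gives a graph $\Sigma\subset\mathbb P^1$, a sign $\varepsilon=\pm1$ on each edge, and an $N\times N$ matrix function $W(z;t)=f(z)h(z)$ on $\Sigma$ (a column times a row). The entries of $W$ are rational in $z$, the entries of the $P_\nu$, and the exponentials $e^{q_{\nu,i}/2}$. The following hold.*

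*(a) The Fredholm determinant*
$$\Delta(t)=\det(1-K),\qquad K(z,z')=\frac{h(z)f(z')}{2\pi i\,(z-z')},\tag{2}$$
*is holomorphic on $\mathcal T$. It vanishes exactly where $\mathcal P(t)$ has no solution, and elsewhere $d\log\Delta=\omega$.*

*(b) There is a rational function $\rho$, depending only on the signed graph and an integer fixed in the construction, with the following property. Put*
$$A_k(t)=\int_\Sigma\varepsilon\,(1-\rho^2)^{k-1}\,W\otimes\Omega_\rho\,\frac{dz}{2\pi i},\qquad g_t=\begin{pmatrix}I&\sum_{k\ge1}A_k(t)w^k\\0&I\end{pmatrix}.\tag{3}$$
*Then, normalizing $\tau_{JMU}$ by (a),*
$$\boxed{\ \tau_{JMU}(t)=\Delta(t)=\tau_{SSW}(g_t;\gamma_*)=\lim_{l\to\infty}\det T_l(g_t^{-1}\gamma_*).\ }$$

Explicitness is essential here, since any number is the tau value of some loop. No differential equation, integral equation or auxiliary Riemann–Hilbert problem is solved in constructing $W$ or $g_t$.

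The loops $g_t$ form part of an abelian group. They are holomorphic in the unit disc and lie in the class $L_{1/2}GL$ of [CW], but they need not be entire. For Painlevé I, II and IV one can take $\mathcal T=\mathbb C$. In general the formula is local in the pole positions and in the leading coefficients of $Q$, and it is available near every point.

**Method and credit.** The main step, in §4, replaces the monodromy problem by one with only block-upper and block-lower triangular jumps. The two kinds meet only where both are trivial. Splitting a jump into triangular factors follows Bertola [B17], and identity (10) is a form of Whitehead's lemma. Lemmas 2 and 3 adapt results of [IIKS] and [BC] to contours that touch and move.

## 2. Two-colour Riemann–Hilbert problems

Split $\mathbb C^N=\mathbb C^{N-1}\oplus\mathbb C$. For a column $u$ and a row $v$ of length $N-1$, put
$$U(u)=\begin{pmatrix}1&u\\0&1\end{pmatrix},\qquad L(v)=\begin{pmatrix}1&0\\v&1\end{pmatrix}.$$

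Fix an integer $\kappa\ge2$. Let $\Sigma$ be a finite graph whose edges are smooth oriented arcs, meeting only at endpoints and in distinct directions. A *two-colour jump* assigns to each edge a matrix $1+W$, holomorphic near the open edge. It has the form $U(u)$ (colour $\varepsilon=1$) or $L(v)$ (colour $\varepsilon=-1$). Each vertex $b$ must be of one of two kinds.

- At a *node*, each incident $W$ is holomorphic and $O(|z-b|^{2\kappa})$ in a sector around its edge.
- At a *junction*, all incident edges have the same colour and their $W$'s are holomorphic near $b$. The sum of the incoming $W$'s equals the sum of the outgoing ones.

The graph is *aligned* if, at each node, $\varepsilon e^{i\kappa\alpha}$ is the same for all incident edges. Here $\alpha$ is the direction in which the edge leaves the node.

These notions, the determinant (2) and the one-form in (7) are Möbius invariant. In §§2–3, and in (3), we use a coordinate in which $\Sigma$ is bounded.

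Let $\varpi(z)=\prod(z-b)^\kappa$, the product being over the nodes. Factor $W=fh$ by
$$f=\varpi^{-1}\binom u0,\ \ h=\varpi e_N^{T}\quad(\varepsilon=1),\qquad\quad f=\varpi e_N,\ \ h=\varpi^{-1}(v,0)\quad(\varepsilon=-1).$$
Then $K(z,z')=0$ when $z$ and $z'$ have the same colour. Near a node, $f$ and $h$ are $O(|z-b|^\kappa)$, and $|z-z'|\ge c(|z-b|+|z'-b|)$ on distinct edges. So $K$ is bounded, and $\Delta$ is defined by the classical Fredholm series.

Let $\Delta_\lambda$ be the determinant for $\lambda W$. It is entire in $\lambda$, and for small $\lambda$
$$\log\Delta_\lambda=-\sum_{m\ge2}\frac{\lambda^m}{m}I_m,\qquad I_m=\int_{\Sigma^m}\frac{\operatorname{tr}W(z_1)\cdots W(z_m)}{(z_1-z_2)\cdots(z_m-z_1)}\prod_j\frac{dz_j}{2\pi i}.\tag{4}$$
Only configurations with alternating colours contribute.

The $+$ side of an edge is its left side.

**Lemma 2.** *We have $\Delta\ne0$ if and only if there is a bounded holomorphic $\Gamma:\mathbb P^1\setminus\Sigma\to SL_N$ with*
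$$\Gamma_+=\Gamma_-(1+W).\tag{5}$$
*Such a $\Gamma$ is unique up to a constant left factor, and $\Theta=\Gamma^{-1}\Gamma'$ is bounded.*

*Proof.* Let $c$ be either the identity matrix or the zero row vector. Given a bounded solution of
$$\varphi(z)=cf(z)+\int_\Sigma\varphi(x)K(x,z)\,dx,\tag{6}$$
put
$$\Gamma_c(z)=c+\int_\Sigma\frac{\varphi(x)h(x)}{x-z}\frac{dx}{2\pi i}.$$
Then $\Gamma_{c,\pm}f=\varphi$. So $\varphi h=\Gamma_{c,\pm}W$, and (5) holds by Plemelj's formula.

Only edges of the opposite colour contribute to the integral in $\Gamma_cW$. Thus the density $\varphi h$ is $W$ multiplied on the left by a function that is holomorphic near the edge and bounded in a sector at each node. At a junction this function is the same for all incident edges. Hence the density vanishes to order at least four at the nodes, and the logarithmic terms of the Cauchy integrals cancel at the junctions. So $\Gamma_c$ and $\Gamma_c'$ are bounded.

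If $\Delta\neq0$, solve (6) with $c=1$. Then $\det\Gamma_1$ is bounded and has no jumps, so it equals $1$.

Conversely, suppose $\Gamma$ exists and $\varphi$ solves (6) with $c=0$. Then $\Gamma_0\Gamma^{-1}$ is bounded, has no jumps and vanishes at infinity. So $\Gamma_0=0$ and $\varphi=0$, and Fredholm's alternative gives $\Delta\ne0$. Uniqueness follows from Liouville's theorem in the same way. ∎

**Lemma 3.** *Let $W(z;t)$ be a holomorphic family of two-colour jumps on graphs $\sigma_t(\Sigma)$, with locally uniform bounds. Assume the diffeomorphisms $\sigma_t$ are holomorphic in $t$ and are Möbius maps near the nodes. Then $\Delta$ is holomorphic in $t$. Where $\Delta\ne0$,*
$$\partial_t\log\Delta=\int_{\sigma_t(\Sigma)}\operatorname{tr}(\Theta\dot W)\frac{dz}{2\pi i}.\tag{7}$$
*Here $\dot W$ is the $t$-derivative at fixed $z$, and either boundary value of $\Theta$ may be used.*

*Proof.* Pulled back to $\Sigma$, the kernel is bounded and holomorphic in $t$. Hence $\Delta$ is holomorphic.

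Let $\Phi$ be the integrand of $I_m$. Since $\kappa\ge2$, both $\Phi$ and its first derivatives are bounded. The motion of the graph contributes to $\partial_tI_m$ the integrals of the exact forms $d_{z_j}(\dot\sigma(z_j)\Phi)$. Their endpoint terms vanish at nodes and cancel at junctions. So only $W$ needs to be differentiated. By cyclic symmetry, for small $\lambda$,
$$\partial_t\log\Delta_\lambda=-\lambda\int\operatorname{tr}\big(\dot W(z)R(z,z)\big)\frac{dz}{2\pi i},$$
where
$$R(x,z)=\sum_{m\ge1}\lambda^m\int\frac{W(z_1)\cdots W(z_m)}{(x-z_1)(z_1-z_2)\cdots(z_m-z)}\prod_j\frac{dz_j}{2\pi i}.$$
In the trace, $z_1$ and $z_m$ have the colour opposite to that of $z$. So the two boundary values agree.

Let $\Gamma$ solve (5) for $\lambda W$, and fix $x$ off the graph. By Liouville's theorem, $\Xi(z)=\Gamma(x)^{-1}\Gamma(z)/(x-z)$ satisfies
$$\Xi(z)=\frac1{x-z}+\lambda\int\frac{\Xi(y)W(y)}{y-z}\frac{dy}{2\pi i}.$$
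Iteration gives $\Xi(z)=(x-z)^{-1}+R(x,z)$. Letting $x\to z$ gives $R(z,z)=-\Theta(z)$.

This proves (7) for $\lambda W$ with $\lambda$ small. Both sides are holomorphic in $\lambda$ off the discrete zero set of $\Delta_\lambda$, so the identity extends to $\lambda=1$. ∎

Write $\langle\phi\rangle=\phi_+-\phi_-$ for the jump of a function. Let $X$ be holomorphic and block diagonal. On an edge we have $WW'=WXW=0$ and $\operatorname{tr}W'X=0$. Also $\Theta_+=(1-W)\Theta_-(1+W)+W'$. These give
$$\langle\operatorname{tr}\Theta X\rangle=-\operatorname{tr}\big(\Theta[X,W]\big),\qquad \big\langle\tfrac12\operatorname{tr}\Theta^2\big\rangle=\operatorname{tr}(\Theta W').\tag{8}$$

## 3. A universal point of the Grassmannian

**Proposition 4.** *Let $\Sigma$ be aligned. There is a rational function $\rho$, depending only on the coloured graph and $\kappa$, such that for every two-colour jump on $\Sigma$ the loop $g$ of (3) satisfies*
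$$\Delta=\tau_{SSW}(g;\gamma_*)=\lim_{l\to\infty}\det T_l(g^{-1}\gamma_*).$$

*Proof.* **Choice of $\rho$.** By alignment, $\varepsilon\overline\varpi/|\varpi|$ extends continuously to $\Sigma$. The Hartogs–Rosenthal theorem [G, Ch. II] says that on a compact set of zero area, every continuous function is a uniform limit of rational functions with poles off the set. Choose such a rational $\rho_0$ within $1/4$ of $\varepsilon\overline\varpi/|\varpi|$.

Put $\rho=c\varpi\rho_0$ with $c>0$ small. On $\Sigma$ minus the nodes,
$$|\arg(\varepsilon\rho)|\le\pi/8,\qquad|\rho|\le1,\qquad|\rho|\asymp|\varpi|.$$
Let $\xi=1-\rho^2$. Then
$$\sqrt{1-\xi}=\varepsilon\rho,\qquad|\xi|^2\le1-(\sqrt2-1)|\rho|^2.$$

It follows that
$$\|A_k\|\le C\int_0^\infty x^{2\kappa}e^{-c'kx^{2\kappa}}dx=O\big(k^{-1-1/(2\kappa)}\big).$$
Also $0<\beta_k=O(k^{-3/2})$. So $g$ and $\gamma_*$ are continuous loops of class $L_{1/2}$. The Hankel matrices $H_A=(A_{j+k+1})_{j,k\ge0}$ and $H_\beta=(\beta_{j+k+1}I)_{j,k\ge0}$ are Hilbert–Schmidt.

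**Traces.** For $|x|,|y|<1$,
$$\sum_{j,k\ge0}\beta_{j+k+1}x^jy^k=\frac{\sqrt{1-y}-\sqrt{1-x}}{x-y}=\frac1{\sqrt{1-x}+\sqrt{1-y}}.\tag{9}$$
At $x=\xi(z)$ and $y=\xi(z')$, the sum of the absolute values of the terms is $O(|\rho(z)\rho(z')|^{-1/2})$. Since $W/\rho$ is bounded, we may insert (3) in $\operatorname{tr}(H_AH_\beta)^m$ and sum under the integral.

Let a subscript $j$ denote the value at $z_j$, with indices taken cyclically. We obtain
$$\operatorname{tr}(H_AH_\beta)^m=\int_{\Sigma^m}\operatorname{tr}(W_1\cdots W_m)\prod_j\frac{\varepsilon_j\,\mathbf r_j\mathbf c_{j+1}}{\varepsilon_j\rho_j+\varepsilon_{j+1}\rho_{j+1}}\,\frac{dz_j}{2\pi i}.$$
The trace in the integrand vanishes unless $\varepsilon_{j+1}=-\varepsilon_j$ for all $j$. In that case the $j$-th fraction equals
$$\frac{\mathbf r_j\mathbf c_{j+1}}{\rho_j-\rho_{j+1}}=\frac1{z_j-z_{j+1}}.$$
So $\operatorname{tr}(H_AH_\beta)^m=I_m$ for $m\ge2$, and the trace is zero for $m=1$. By (4), the entire functions $\Delta_\lambda$ and $\det(1-\lambda H_AH_\beta)$ coincide.

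**The SSW tau function.** Write $A=\sum A_kw^k$. For $(x,y)\in H_+$ we have
$$\mathsf h(x,y)=(0,p_-\beta x),\qquad \mathsf a^{-1}\mathsf b\,\mathsf h(x,y)=(-p_+Ap_-\beta x,\,0).$$
The matrix of $p_+Ap_-\beta$ is $H_AH_\beta$. Hence $\tau_{SSW}=\det(1-H_AH_\beta)=\Delta$.

**The Toeplitz limit.** We have
$$g^{-1}\gamma_*=\begin{pmatrix}I-A\beta&-A\\ \beta I&I\end{pmatrix}.$$
Taking a Schur complement gives
$$\det T_l(g^{-1}\gamma_*)=\det\big(1-T_l(A\beta)+T_l(A)T_l(\beta I)\big).$$
The $(j,k)$ block of $T_l(A\beta)-T_l(A)T_l(\beta I)$ is $\sum_{i\ge1}A_{j+i}\beta_{k+i}=(H_AH_\beta)_{jk}$. So these determinants are the finite sections of $\det(1-H_AH_\beta)$. They converge to it because $H_AH_\beta$ is trace class. ∎

## 4. From monodromy data to a two-colour jump

### 4.1 Three algebraic facts

Write $M\equiv M'$ at $b$ if $M-M'=O((\zeta-b)^{4\kappa})$.

**(F1)** If $\delta_0=1+vu\neq0$, direct multiplication gives
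$$\begin{pmatrix}1+uv&0\\0&\delta_0^{-1}\end{pmatrix}=L(-v/\delta_0)\,U(u)\,L(v)\,U(-u/\delta_0).\tag{10}$$
In particular, every elementary matrix is a product of $U$'s and $L$'s. So the constant $U$'s and $L$'s generate $SL_N(\mathbb C)$.

**(F2)** *Given holomorphic $SL_N$-valued germs at finitely many points, there is $B\in SL_N(\mathbb C[\zeta])$ that is $\equiv$ each germ at its point.*

Indeed, Gaussian elimination over the local ring of germs writes each germ as a product of elementary matrices $1+x(\zeta)E_{ij}$. Replace each $x$ by a Hermite interpolation polynomial that is $\equiv x$ at that point and $\equiv0$ at the other points. Then multiply the results.

**(F3)** *Let $M$ be holomorphic and $SL_N$-valued near an arc from $b'$ to $b''$. Suppose $M\equiv1$ at both ends, and the leading principal minors of $M$ do not vanish on the arc. Then $M$ is a product of $4N-2$ holomorphic $U$'s and $L$'s, each equal to $1+O((\zeta-b)^{2\kappa})$ at both ends $b$.*

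To see this, write
$$M=\begin{pmatrix}\tilde M&x\\y&*\end{pmatrix}=L(y\tilde M^{-1})\begin{pmatrix}\tilde M&0\\0&1/\det\tilde M\end{pmatrix}U(\tilde M^{-1}x).$$
Let $\tilde M_k$ have the first $k$ columns of $\tilde M$ and the remaining columns of the identity. Its determinant is the $k$-th leading minor. Put $\eta=((\zeta-b')(\zeta-b''))^{2\kappa}$. Then
$$\tilde M_{k-1}^{-1}\tilde M_k=1+u_kv_k,\qquad u_k=\eta^{-1}\tilde M_{k-1}^{-1}(\tilde M-1)e_k,\qquad v_k=\eta\, e_k^T.$$
The product of these $N-1$ factors is $\tilde M$. Apply (10) to each.

### 4.2 Frames

Let $\mathbb C^N=(\mathbb C^n)^p\oplus\mathbb C$. Let $\iota_\nu(M)$ be the block diagonal matrix with $M$ in block $\nu$ and the identity elsewhere. Choose signed permutation matrices $\Pi_\nu\in SL_N$ with $\iota_1(M)\Pi_\nu=\Pi_\nu\iota_\nu(M)$ for all $M$.

A *frame* is a formal expression $Z=\iota_1(Y)B$. Here $Y$ is a branch of the unknown solution and $B$ is a known holomorphic $SL_N$-valued function. A change of branch is absorbed into $B$ using the monodromy. The jump $F=Z_-^{-1}Z_+$ between two frames does not involve $Y$. It is therefore defined whether or not $\mathcal P(t)$ is solvable.

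If $F=F_1\cdots F_m$, we can *split* the edge into $m$ nearby edges with jumps $F_1,\dots,F_m$. The frames between them are $Z_-F_1\cdots F_j$. When the endpoints are kept, we call the result a *lens*.

### 4.3 The construction

Shrink the sectors in (D3) so that at each pole they are disjoint and avoid the ray $\alpha_0$. Fix $\kappa\ge12N$ so large that each has opening greater than $18\pi/\kappa$. Choose $r$ so that the discs $D_\nu=\{|\zeta_\nu|\le4r\}$ are disjoint.

**Step 1: outside the circles $|\zeta_\nu|=2r$.** Join these circles in a chain by $p-1$ disjoint cuts, radial inside the discs. The remaining region is simply connected; give it the frame $\iota_1(Y)$. Each cut has a constant jump. By (F1), split it into disjoint parallel *strings*, each carrying a constant $U$ or $L$.

**Step 2: inside the circles $|\zeta_\nu|=r$.** In the $k$-th sector use the frame
$$\iota_1\big(YC_\nu S_1\cdots S_kP^{-1}\big)\Pi_\nu .$$
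By (D4) there is no jump on the ray $\alpha_0$. On the ray $\alpha_k$ the jump is $1+V$, where $V=s_k(Pe_i)(e_j^TP^{-1})$ is placed in block $\nu$.

Every line that reaches the annulus $r\le|\zeta_\nu|\le2r$ now has a jump $1+V$ with $V^2=0$.

**Step 3: forks.** Replace the last segment of each such line by a thin triangle. Its base is a short arc $b'b''$ of the boundary of the annulus. Its apex is the pole for a Stokes ray, and the point with $|\zeta_\nu|=3r$ for a string.

Let $Z$ and $Z(1+V)$ be the frames on the sides of $b'$ and $b''$ respectively. Choose a polynomial $\psi$ with $\psi\equiv0$ at $b'$ and $\psi\equiv1$ at $b''$. Give the triangle the frame $Z(1+\psi V)$.

The two sides, oriented like the original line, carry the jumps $1+\psi V$ and $1+(1-\psi)V$. Each is $\equiv1$ at its base point. For a string, the apex is a junction. For a Stokes ray, we call the two sides *tails*.

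**Step 4: the annuli.** Cut each annulus into two halves by radial segments that avoid the bases. Mark the endpoints of these segments and all base points. At each marked point, the adjacent frames outside the annulus are $\equiv$ one another.

By (F2), each half has a frame $\iota_1(Y)B$, with $B$ polynomial, that is $\equiv$ these frames at all marked points on its boundary. Every edge of a half-annulus now has a jump that is holomorphic near the closed edge and $\equiv1$ at both ends.

**Step 5: lenses.** On each edge of a half-annulus, the leading minors of the jump equal $1$ at the ends. So they have finitely many zeros near the edge. Move the edge slightly to avoid these zeros, and split it into a lens by (F3).

A tail with base point $b$ has jump $1+\phi V$, where $\phi$ is $\psi$ or $1-\psi$. Put $\bar q=(q_i+q_j)/2$ and, in block $\nu$,
$$u=s_k\,\phi\,(\zeta-b)^{-2\kappa}e^{-\bar q}\,Pe_i,\qquad v=(\zeta-b)^{2\kappa}e^{\bar q}\,e_j^TP^{-1}.\tag{11}$$
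Then $vu=0$ and $uv=\phi V$. Split the tail into a lens of four edges by (10). Every jump $F$ is now a $U$ or an $L$.

**Step 6: alignment.** Fewer than $12N\le\kappa$ edges meet at a marked point, and all frames there are holomorphic in a full neighbourhood. Bend the edges near the point, keeping their cyclic order. Make the $j$-th edge leave in direction $2\pi j/\kappa$ if it is a $U$, and $(2j+1)\pi/\kappa$ if it is an $L$.

At a pole, each Stokes ray has become eight edges. Bend them in the same way inside their sector, which is wide enough by the choice of $\kappa$. Call the resulting graph $\Sigma$.

**Step 7: time dependence.** Put
$$G=\operatorname{diag}\big(e^{\theta_1},\dots,e^{\theta_p},1\big),\qquad W=G(F-1)G^{-1}.$$
The matrix $G$ is block diagonal, and holomorphic and invertible away from the poles. So conjugation preserves the colours and the conditions at junctions and marked points.

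On a tail, since $e^\theta P=Pe^Q$, conjugation turns both exponentials in (11) into $e^{(q_i-q_j)/2}$. By (D3), $W$ then vanishes to infinite order at the pole. Hence $W$ is a two-colour jump on an aligned graph. Its nodes are the marked points and the poles that have Stokes rays. Its entries have the form stated in Theorem 1.

When the poles move from their initial positions $a_\nu^0$, move $\Sigma$ by
$$\sigma(z)=z+\sum_{a_\nu\neq\infty}(a_\nu-a_\nu^0)\chi_\nu(z).$$
Here $\chi_\nu$ is a smooth compactly supported cutoff, equal to $1$ near $D_\nu$ and $0$ near the other discs. Inside $D_\nu$ we keep each $F$ fixed as a function of $\zeta_\nu$. On the strings, $F$ is constant. Thus Lemma 3 applies to all the times.

## 5. Proof of Theorem 1

Part (b) follows from part (a) and Proposition 4. Holomorphy of $\Delta$ follows from Lemma 3. It remains to locate the zeros and compute the derivatives. We return to the original coordinate $z$.

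### 5.1 Zeros

Suppose $Y$ solves $\mathcal P(t)$. Put $\Gamma=ZG^{-1}$ on each face. Then (5) holds. In the sectors at $a_\nu$,
$$\Gamma=\Pi_\nu\,\iota_\nu(\hat Y_\nu)\prod_{\mu\ne\nu}\iota_\mu(e^{-\theta_\mu}).\tag{12}$$
In the thin faces at $a_\nu$, $\Gamma$ differs from (12) by factors exponentially close to $1$. So $\Gamma$ is bounded, and $\Delta\ne0$ by Lemma 2.

Conversely, let $\Delta\ne0$ and let $\Gamma$ solve (5). On a face with frame $\iota_1(Y)B$, put $\mathbf Y=\Gamma GB^{-1}$. These functions continue one another across the edges and are bounded at all vertices other than the poles.

They define an $SL_N$-valued multivalued function whose monodromy is $\iota_1$ of the given one. Moreover $\mathbf Y\iota_1(C_\nu S_1\cdots S_kP^{-1}e^{-\theta})$ is bounded in the $k$-th sector at $a_\nu$.

The last $N-n$ columns of $\mathbf Y$ are single-valued and bounded, hence constant. After left multiplication by a constant element of $SL_N$, they are the last columns of the identity. The upper left $n\times n$ block of $\mathbf Y$ then solves $\mathcal P(t)$.

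From now on, $\Delta\ne0$ and $\Gamma=ZG^{-1}$.

### 5.2 Irregular times

Let a dot denote the derivative in an irregular time, and put
$$X=\dot GG^{-1}=\operatorname{diag}(\dot\theta_1,\dots,\dot\theta_p,0).$$
Off the tail lenses, $F$ does not depend on this time, so $\dot W=[X,W]$. On a tail lens, (11) gives
$$\dot W=\tfrac12(\dot q_i-\dot q_j)W=[X+\dot{\bar q}E_{NN},W].$$

We first show that the extra term contributes nothing. By (7) and (8), its contribution is $-\int\langle\dot{\bar q}\,\Theta_{NN}\rangle\frac{dz}{2\pi i}$, taken over the four edges of the lens.

Let $\Theta^0$ be the analytic continuation of $\Theta$ through the lens from its right side. The total jump across the lens has the form $\operatorname{diag}(*,1)$. So the function $\dot{\bar q}\,(\Theta-\Theta^0)_{NN}$ vanishes on both sides of the lens. It has the same jumps as $\dot{\bar q}\,\Theta_{NN}$. It is bounded inside the lens, because $\Theta-\Theta^0$ is exponentially small at the pole. Cauchy's theorem in the three faces of the lens shows that the contribution is zero.

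Therefore
$$\partial_t\log\Delta=-\int_\Sigma\langle\operatorname{tr}\Theta X\rangle\frac{dz}{2\pi i}=-\sum_\nu\lim_{\epsilon\to0}\oint_{|\zeta_\nu|=\epsilon}\operatorname{tr}(\Theta X)\frac{dz}{2\pi i}.$$
The second equality is Cauchy's theorem in all faces of $\Sigma$.

By (12), $\Theta$ has the same asymptotic series in all faces at $a_\nu$, and its $\nu$-th block is $\hat Y_\nu^{-1}\hat Y_\nu'$. Only the $\nu$-th block of $X$ is singular at $a_\nu$. Hence
$$\partial_t\log\Delta=-\sum_\nu\operatorname*{res}_{a_\nu}\operatorname{tr}\big(\hat Y_\nu^{-1}\hat Y_\nu'\,\dot\theta_\nu\big)dz,$$
in agreement with (1).

### 5.3 Pole positions

Now differentiate in a finite $a_\nu$. Write $G'G^{-1}=X_0+X_1$, where $X_0$ is the $\nu$-th block and $X_1$ consists of the other blocks. Then $X_1$ is holomorphic in $D_\nu$. The matrix $X_0$ is holomorphic outside $D_\nu$ and is $O(z^{-2})$ at infinity.

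Inside $D_\nu$, the functions $F$ and $\theta_\nu$ depend on $z$ and $a_\nu$ only through $z-a_\nu$. Outside $D_\nu$, only $\theta_\nu$ depends on $a_\nu$. Therefore
$$\dot W=-W'+[X_1,W]\ \text{ in }D_\nu,\qquad \dot W=-[X_0,W]\ \text{ outside }D_\nu.$$

By (8), $\operatorname{tr}(\Theta\dot W)$ equals $-\langle\frac12\operatorname{tr}\Theta^2+\operatorname{tr}\Theta X_1\rangle$ inside and $\langle\operatorname{tr}\Theta X_0\rangle$ outside. The corresponding one-forms are bounded in their regions, by Lemma 2. Cauchy's theorem on each side of $\partial D_\nu$ gives
$$\partial_{a_\nu}\log\Delta=\oint_{\partial D_\nu}\Big(\tfrac12\operatorname{tr}\Theta^2+\operatorname{tr}(\Theta\,G'G^{-1})\Big)\frac{dz}{2\pi i}.$$

The function $\operatorname{tr}(G'G^{-1})^2=\operatorname{tr}X_0^2+\operatorname{tr}X_1^2$ has zero integral over $\partial D_\nu$. So we may replace the integrand by
$$\tfrac12\operatorname{tr}(\Theta+G'G^{-1})^2=\tfrac12\operatorname{tr}(Z^{-1}Z')^2.$$
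On $\partial D_\nu$, every frame is $\iota_1(Y)$ times a constant. The last expression is therefore $\frac12\operatorname{tr}\mathcal A^2$, and
$$\partial_{a_\nu}\log\Delta=\operatorname*{res}_{a_\nu}\tfrac12\operatorname{tr}\mathcal A^2\,dz .$$
Thus $d\log\Delta=\omega$, and Theorem 1 is proved. ∎

## 6. Consequences

### 6.1 Painlevé I, II and IV

In the Jimbo–Miwa systems for Painlevé II and IV [JM], the poles are fixed and $t$ is a non-leading coefficient of $Q$. So Theorem 1 holds with $\mathcal T=\mathbb C$, for all monodromy data. The ramified case gives the following.

**Corollary 5.** *Every solution of $y''=6y^2+t$ has the form*
$$y=-\partial_t^2\log\Delta(t)=-\partial_t^2\log\lim_{l\to\infty}\det T_l(g_t^{-1}\gamma_*),\qquad t\in\mathbb C,$$
*with $W$ and $g_t$ constructed as above from its Stokes multipliers.*

*Proof.* We use the standard isomonodromy description [K, FIKN], in which $\sigma_1,\sigma_3$ are Pauli matrices. Each solution corresponds to a family with one pole, at infinity, and five elementary Stokes factors. Its canonical solutions satisfy
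$$Y\sim P\big(1-\mathcal H\sigma_3z^{-1/2}+O(z^{-1})\big)e^Q,$$
where
$$P=\tfrac{i}{\sqrt2}\,z^{\sigma_3/4}(\sigma_1+\sigma_3),\qquad Q=\big(\tfrac45z^{5/2}+tz^{1/2}\big)\sigma_3,\qquad\mathcal H=\tfrac12y'^2-2y^3-ty.$$
Here $\theta=(\frac45z^2+t)\begin{pmatrix}0&z\\1&0\end{pmatrix}$, so (D1)–(D4) hold for all $t\in\mathbb C$. Substituting the expansion in (1) gives $\omega=\mathcal H\,dt$. Finally, $d\mathcal H/dt=-y$. ∎

### 6.2 A worked example

For homogeneous Painlevé II, $y''=2y^3+ty$, the construction can be shortened and done with $N=2$. In the Flaschka–Newell system [FIKN],
$$P=1,\qquad\theta=-\tfrac12\vartheta\sigma_3,\qquad\vartheta(z)=2i\big(\tfrac43z^3+tz\big).$$
The ray $\arg z=(2k-1)\pi/6$ carries $S_k=1+V_k$. Here $V_k=s_kE_{21}$ for odd $k$ and $V_k=s_kE_{12}$ for even $k$. The constraints are $s_{k+3}=-s_k$ and $S_1\cdots S_6=1$. One has $y^2=-\partial_t^2\log\tau_{JMU}$.

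Take $\kappa=2$ and $b_k=e^{i\pi k/3}$. Choose polynomials as follows.

- For $1\le k\le5$, take $\psi_k\equiv0$ at $b_0,\dots,b_{k-1}$ and $\psi_k\equiv1$ at $b_k,\dots,b_5$.
- For $1\le k\le6$, take $\phi_k\equiv0$ at $b_{k-1}$ and $\phi_k\equiv1$ at $b_k$.

Draw tails from $b_{k-1}$ and $b_k$ to infinity, in distinct directions close to the $k$-th ray. Give them the jumps $1+\phi_kV_k$ and $1+(1-\phi_k)V_k$. Give the side $[b_{k-1},b_k]$ of the hexagon the polynomial jump
$$M=(1-\phi_kV_k)(S_1\cdots S_{k-1})^{-1}(1+\psi_1V_1)\cdots(1+\psi_5V_5).$$
Move this side off the zeros of $M_{11}$. With $\eta=((z-b_{k-1})(z-b_k))^4$, split it by
$$M=L\Big(\frac{M_{21}-\eta}{M_{11}}\Big)\,U\Big(\frac{M_{11}-1}{\eta}\Big)\,L(\eta)\,U\Big(\frac{M_{12}-(M_{11}-1)/\eta}{M_{11}}\Big).$$

This gives 18 edges $\Sigma_U$ with jumps $U(u)$ and 18 edges $\Sigma_L$ with jumps $L(v)$. The functions $u$ and $v$ are rational on each edge and independent of $t$.

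The arguments of §§5.1–5.2 apply with $G=e^\theta$, and there are no tail lenses. Expanding (2) gives, for all Stokes data and all $t\in\mathbb C$,
$$\tau_{JMU}(t)=\sum_{m\ge0}\frac1{m!^2}\int_{\Sigma_U^m}\int_{\Sigma_L^m}\det\Big[\frac1{x_j-x'_k}\Big]^2\prod_{j=1}^m u(x_j)\,v(x'_j)\,e^{\vartheta(x'_j)-\vartheta(x_j)}\frac{dx_j\,dx'_j}{(2\pi i)^2}.$$
For the Toeplitz form, take $\kappa$ larger and align the graph as in Step 6.

### 6.3 The problems of Cafasso and Wu

The tau functions of [CW] also come from the point $\gamma_*H_+$. Let $\gamma$ be holomorphic and invertible on $1<|z|\le\infty$. Let $g(z;t)$ be invertible, entire in $z$ and holomorphic in $t$.

Mark two points on the circle $|z|=2$, and put $M=\operatorname{diag}(\gamma,1/\det\gamma)$. By (F2), choose a polynomial $B$ with $MB\equiv1$ at both points. Apply Steps 5–7 to the jump $MB$, with $G=\operatorname{diag}(g^{-1},1)$.

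Outside the graph, the upper left block of $\Gamma$ is the exterior solution $\Psi_-$ of the problem with jump $g^{-1}\gamma$. Equations (7) and (8) give
$$\partial_t\log\Delta=-\oint_{|z|=3}\operatorname{tr}\big(\Psi_-^{-1}\Psi_-'\,g^{-1}\partial_tg\big)\frac{dz}{2\pi i}.$$
This is the definition of $\partial_t\log\tau_{JMU}$ in [CW]. Proposition 4 then expresses their tau function through $\gamma_*$ as well.

## References

[B10] M. Bertola, *The dependence on the monodromy data of the isomonodromic tau function*, Comm. Math. Phys. 294 (2010); arXiv:0902.4716.

[B17] M. Bertola, *The Malgrange form and Fredholm determinants*, SIGMA 13 (2017), 046; arXiv:1703.00046.

[BC] M. Bertola, M. Cafasso, *The transition between the gap probabilities from the Pearcey to the Airy process; a Riemann–Hilbert approach*, arXiv:1005.4083.

[CGL] M. Cafasso, P. Gavrylenko, O. Lisovyy, *Tau functions as Widom constants*, Comm. Math. Phys. 365 (2019); arXiv:1712.08546.

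[CW] M. Cafasso, C.-Z. Wu, *Tau functions and the limit of block Toeplitz determinants*, arXiv:1404.5149.

[D19] H. Desiraju, *The τ-function of the Ablowitz–Segur family of solutions to Painlevé II as a Widom constant*, arXiv:1906.11517.

[D21] H. Desiraju, *Fredholm determinant representation of the homogeneous Painlevé II τ-function*, arXiv:2008.01142.

[DDG] F. Del Monte, H. Desiraju, P. Gavrylenko, *Isomonodromic tau functions on a torus as Fredholm determinants, and charged partitions*, Comm. Math. Phys. 398 (2023); arXiv:2011.06292.

[DR] H. Desiraju, P. Roffelsen, *A tau function for q-Painlevé VI as a Fredholm determinant*, arXiv:2608.03345.

[FIKN] A. Fokas, A. Its, A. Kapaev, V. Novokshenov, *Painlevé Transcendents: The Riemann–Hilbert Approach*, AMS, 2006.

[G] T. Gamelin, *Uniform Algebras*, Prentice-Hall, 1969.

[GL] P. Gavrylenko, O. Lisovyy, *Fredholm determinant and Nekrasov sum representations of isomonodromic tau functions*, Comm. Math. Phys. 363 (2018); arXiv:1608.00958.

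[IIKS] A. Its, A. Izergin, V. Korepin, N. Slavnov, *Differential equations for quantum correlation functions*, Int. J. Mod. Phys. B 4 (1990).

[JM] M. Jimbo, T. Miwa, *Monodromy preserving deformation of linear ordinary differential equations with rational coefficients II*, Physica D 2 (1981).

[JMU] M. Jimbo, T. Miwa, K. Ueno, *Monodromy preserving deformation of linear ordinary differential equations with rational coefficients I*, Physica D 2 (1981).

[K] A. Kapaev, *Quasi-linear Stokes phenomenon for the Painlevé first equation*, J. Phys. A 37 (2004).

[M] T. Miwa, *Painlevé property of monodromy preserving deformation equations and the analyticity of τ functions*, Publ. RIMS 17 (1981).

[P] J. Palmer, *Zeros of the Jimbo, Miwa, Ueno tau function*, arXiv:solv-int/9810004.

[SW] G. Segal, G. Wilson, *Loop groups and equations of KdV type*, Publ. Math. IHÉS 61 (1985).
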